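\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\Qm}{\mathcal{Q}}
\newcommand{\qu}{\mathrm{qu}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}

\title[Mabuchi rays and the Rubinstein--Zelditch conjecture]{Coherent state transforms, Mabuchi rays and \\ the Rubinstein--Zelditch conjecture}
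\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rubinstein and Zelditch conjectured that the initial value problem for geodesics in the space of Kähler metrics can be solved, as long as it has a solution, by quantizing the initial velocity, continuing the resulting unitary group to imaginary time and passing to a classical limit. This was known for toric data, and for real-analytic data in short time. We prove it for arbitrary smooth data, up to the smaller of the forward and backward lifespans. We then show that the conjecture is false in general and that this range is sharp: every polarized manifold carries infinite smooth geodesic rays whose quantum potential ceases to solve the equation arbitrarily soon after the backward lifespan has elapsed.

The first result is a uniform bound on a generalized coherent state transform. The second comes from the Fourier harmonics of a locally defined circle action, which give the quantum potential in closed form.
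\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $L$ be an ample line bundle on a compact connected complex manifold $X$ of dimension $n$, and let $\cM$ be the space of smooth Hermitian metrics $e^{-\phi}$ on $L$ with positive curvature. The geodesics of Mabuchi's metric on $\cM$ are the solutions of
\begin{equation}\label{geod}
 \ddot\phi_t = |\bar\partial\dot\phi_t|^2_{\phi_t} .
\end{equation}
This is a homogeneous complex Monge--Ampère equation \cite{Se,Do}, and its initial value problem is ill-posed. Given $\phi_0\in\cM$ and $H\in C^\infty(X,\RR)$, the \emph{forward lifespan} $t_+\in[0,\infty]$ is the supremum of the $T$ for which there is a smooth geodesic on $[0,T]$ starting at $\phi_0$ with $\dot\phi_0=H$. The \emph{backward lifespan} $t_-$ is defined in the same way using $[-T,0]$.

The same data determine a quantum evolution which exists for all time. Let $\Qm$ be the Toeplitz operator with symbol $H$ on $\HH_k=H^0(X,L^k)$, for the inner product given by $\phi_0$, and let $\{s_j\}$ be an orthonormal basis. Rubinstein and Zelditch \cite{RZ1} continue the unitary group generated by $k\Qm$ to imaginary time and form
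\begin{equation}\label{qpot}
 \psi^k_t := \frac1k\log\sum_j \big|e^{tk\Qm/2}s_j\big|^2e^{-k\phi_0},
 \qquad
 \psi^{\qu}_t := \Big(\limsup_{k\to\infty}\psi^k_t\Big)^* ,
\end{equation}
where the star denotes upper semicontinuous regularization. They conjectured that this \emph{quantum analytic continuation potential} solves the initial value problem for as long as the problem has a solution. Let the \emph{quantum lifespan} $t_\qu$ be the supremum of the $T$ for which $\phi_0+\psi^\qu_t$ is a weak geodesic on $(0,T)$. The conjecture asserts in particular that $t_\qu\geq t_+$.

Our first main theorem confirms it whenever the geodesic can be followed equally far in both directions. No symmetry or analyticity is assumed.

\begin{theorem*}[see Thm.~\ref{thm_conv} below]
Let $\phi_t$, $|t|\leq T$, be a smooth geodesic in $\cM$. Then, for $k$ large,
\[
 \sup_{|t|\leq T}\ \sup_X\ \Big|\psi^k_t-\frac{n\log k}{k}-(\phi_t-\phi_0)\Big|\leq\frac Ck .
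\]
In particular $t_\qu\geq\min\{t_+,t_-\}$ for all smooth initial data.
\end{theorem*}

The backward lifespan cannot be removed from this statement. To see this we use metrics which equal $|z|^2$ on a coordinate ball $D=\{|z|<r\}$, and the velocity $H=-b(|z|^2)$, where $b$ is smooth, convex, positive on $[0,r^2)$ and zero on $[r^2,\infty)$. These data have $t_+=\infty$, and the function $\psi_t=\phi_t-\phi_0$ does not depend on the metric outside $D$. Our second main result computes the quantum potential.

\begin{theorem*}[see Thm.~\ref{thm_formula}]
For a Baire generic metric $\phi_0$ among those equal to $|z|^2$ on $D$, and for all $t\geq0$,
\[
 \psi^\qu_t=\max\big\{\psi_t,\,-(r-|z|)^2\big\}\ \text{ on } D,
 \qquad \psi^\qu_t=0\ \text{ on } X\setminus D .
\]
\end{theorem*}

At the center of the ball the geodesic descends linearly, $\psi_t=-tb(0)$, while the quantum potential stops at the level $-r^2$. Choosing $b$ suitably, we obtain a counterexample which matches the first theorem.

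\begin{theorem*}[see Thm.~\ref{thm_counter}]
For every $(X,L)$ and every $\varepsilon>0$ there are smooth initial data with
\[
 t_+=\infty,\qquad t_-\geq1,\qquad t_\qu\leq1+\varepsilon .
\]
Hence the Rubinstein--Zelditch conjecture fails on every polarized manifold.
\end{theorem*}

The method comes from the work of Baier, Hilgert, Kaya, Mourão and Nunes \cite{BHKMN} on the cotangent bundle of a compact group. They follow the Mabuchi ray generated by a convex function $h$ of the moment map of a torus which acts only on an open subset. They lift this ray to quantum states by the generalized coherent state transform $e^{t\hat h}\circ e^{-t\Qm(h)}$ of \cite{KMN}, which extends Hall's transform \cite{Ha}, and they observe that the Fourier harmonic of highest weight eventually dominates. In Section~\ref{sec_cst} we form the same transform for an arbitrary Hamiltonian, with the Toeplitz operator as quantum operator, and bound it together with its inverse. In Sections~\ref{sec_rays} and~\ref{sec_generic} we use the domination of high harmonics against the conjecture. The quantum operator of \cite{BHKMN} is diagonal by definition. A Toeplitz operator couples different harmonics by exponentially small amounts, and imaginary time amplifies these couplings until they determine the limit.

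To our knowledge, the conjecture had been proved in two situations. Rubinstein and Zelditch \cite{RZ1} treated torus-invariant data. Deleporte and Zelditch \cite{DZ} treated real-analytic data for sufficiently short time, using analytic Fourier integral operators. Real-analytic data have $t_\pm>0$ by the Cauchy--Kovalevskaya theorem, so our first theorem contains that case of the conjecture and identifies an interval on which it holds. That the leaves of a smooth solution continue the Hamiltonian orbits of $H$ analytically is used in \cite{RZ3} to obstruct solutions, and in \cite{MN} to construct them. For the boundary value problem, convergence of the quantized geodesics is due to Phong and Sturm \cite{PS}, with refinements by Berndtsson \cite{Be} and by Song and Zelditch \cite{SZ}. Those results require both endpoints to be quantized, and do not apply to (\ref{qpot}). Finally, Christ \cite{Chr} showed that Bergman kernels of smooth metrics need not decay exponentially in $k$ off the diagonal. Our counterexample is close in spirit, although the couplings in it are exponentially small.

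The questions which remain are stated in Section~\ref{sec_outlook}.

\section{Preliminaries}

\subsection{Notations and conventions}
For $\phi\in\cM$ we put $\omega_\phi=\frac{i}{2\pi}\partial\bar\partial\phi$ and $dV_\phi=\omega_\phi^n/n!$. Sections of $L^k$ carry the inner product
\[
 \langle u,v\rangle=\int_X u\bar v\,e^{-k\phi}\,dV_\phi .
\]
We write $\nabla$ for the Chern connection and $\Pi$ for the orthogonal projection onto $\HH_k$. The Toeplitz operator with symbol $f$ is $s\mapsto\Pi(fs)$. The integer $k$ is always large, and $C,c$ denote positive constants independent of $k$.

The following facts are standard. See \cite{MM} for (a) and the diagonal bounds in (c), and \cite{MM2} for the off-diagonal bound. Part (b) follows by integrating the Laplacian of $|s|^2e^{-k\phi}$.

\begin{proposition}\label{prop_std}
Uniformly for $\phi$ in a smooth compact family in $\cM$:
\begin{itemize}
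\item[(a)] $\|u-\Pi u\|\leq Ck^{-1/2}\|\bar\partial u\|$ for every smooth section $u$ of $L^k$.
\item[(b)] $\|\nabla s\|\leq Ck^{1/2}\|s\|$ for $s\in\HH_k$.
\item[(c)] The pointwise norm of the kernel of $\Pi$ satisfies
\[
 |\Pi(x,x)|\geq ck^n,\qquad |\Pi(x,y)|\leq Ck^ne^{-c\sqrt k\,d(x,y)} .
\]
\end{itemize}
\end{proposition}

By the Cauchy--Schwarz inequality, the potentials (\ref{qpot}) have the extremal description
\begin{equation}\label{extremal}
 e^{k\psi^k_t(x)}=\sup_{0\neq s\in\HH_k}\frac{|(e^{tk\Qm/2}s)(x)|^2e^{-k\phi_0(x)}}{\|s\|^2} .
\end{equation}

\subsection{Mabuchi geodesics}

\subsubsection{The Monge--Ampère foliation}
Let $\phi_t$, $|t|\leq T$, be a smooth geodesic with $\dot\phi_0=H$, and write $\omega_t=\omega_{\phi_t}$. Let $V_t$ be the $(1,0)$ vector field defined by $V_t^j(\phi_t)_{j\bar l}=(\dot\phi_t)_{\bar l}$, so that (\ref{geod}) reads $\ddot\phi_t=V_t\dot\phi_t$. On the strip $\Sigma=\{\tau\in\CC\mid|\re\tau|\leq T\}$ we write $t=\re\tau$, and we put $\Phi(\tau,x)=\phi_t(x)$.

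\begin{proposition}[\cite{Se,Do}]\label{prop_foliation}
There is a smooth family of diffeomorphisms $f_\tau$ of $X$, $\tau\in\Sigma$, with $f_0=\id$, such that:
\begin{itemize}
\item[(a)] each leaf $\tau\mapsto(\tau,f_\tau(x))$ is holomorphic and tangent to the kernel of $\partial\bar\partial\Phi$;
\item[(b)] $f_\tau^*\omega_t=\omega_0$ and $\dot\phi_t\circ f_\tau=H$.
\end{itemize}
\end{proposition}

\begin{proof}
By (\ref{geod}), the kernel of $\partial\bar\partial\Phi$ is spanned by $\Xi=\partial_\tau-\frac12V_t$ and $\overline\Xi$. The kernel of a closed form of constant rank is integrable. It therefore defines a flat connection on $\Sigma\times X\to\Sigma$, and we let $f_\tau$ be its parallel transport. This transport preserves the form, and $\Xi\dot\phi_t=\frac12(\ddot\phi_t-V_t\dot\phi_t)=0$.
\end{proof}

\subsubsection{Weak geodesics}
A path $\phi_0+u_t$ is a \emph{weak geodesic} if $\Phi=\phi_0+u_{\re\tau}$ is locally bounded and plurisubharmonic, and $(i\partial\bar\partial\Phi)^{n+1}=0$ in the sense of Bedford and Taylor. The Monge--Ampère energy $\EE$ is determined on bounded potentials, up to a constant, by
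\begin{equation}\label{energy}
 \EE(u)-\EE(v)=\frac1{n+1}\sum_{j=0}^n\int_X(u-v)\,\omega_{\phi_0+u}^j\wedge\omega_{\phi_0+v}^{n-j} .
\end{equation}
Along a weak geodesic on an open interval, $\EE(u_t)$ is an affine function of $t$ \cite[\S6]{BBGZ}.

\section{The coherent state transform along a two-sided geodesic}\label{sec_cst}

In this section $\phi_t$, $|t|\leq T$, is a smooth geodesic. Objects defined by $\phi_t$ carry the index $t$, and all constants are uniform in $t$. We write $\Qm_ts=\Pi_t(\dot\phi_ts)$, so that $\Qm_0=\Qm$.

\subsection{Lifting the imaginary time flow}
Pull $L^k$ back to $\Sigma\times X$ and give it the Chern connection of $e^{-k\Phi}$. By Proposition~\ref{prop_foliation}(a), this connection is flat along the leaves. For a smooth section $u$ of $L^k$ on $X$, let $(W_\tau u)(x)$ be the parallel transport of $u(f_\tau(x))$ along the leaf from $(\tau,f_\tau(x))$ to $(0,x)$.

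\begin{lemma}\label{lem_W}
The operators $W_\tau$ have the following properties.
\begin{itemize}
\item[(a)] $\|W_\tau u\|_0=\|u\|_t$ and $W_\tau(\dot\phi_tu)=H\,W_\tau u$.
\item[(b)] $W_\tau\nabla^t_Yu=\nabla^0_{f_\tau^*Y}W_\tau u$ for every complex vector field $Y$.
\item[(c)] If $s\in\HH_k$, then $\tau\mapsto(W_\tau s)(x)$ is holomorphic for every $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Parallel transport is unitary, so (a) follows from Proposition~\ref{prop_foliation}(b). The Lie derivative of the connection form along the horizontal lift of a vector field is the contraction of that field with the curvature. It vanishes for fields tangent to the leaves, which gives (b). Finally, a parallel frame along a leaf is holomorphic, and so is the restriction of $s$ to the leaf. This gives (c).
\end{proof}

The complex structures $J_t=f_t^*J$, where $J$ is that of $X$, are all compatible with $\omega_0$. By (b), $W_t\HH_k$ is the space of $J_t$-holomorphic sections of the fixed prequantum bundle $(L^k,\nabla^0)$.

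\begin{definition}
The \emph{coherent state transform} of the geodesic is
\[
 C_t:=W_t\circ e^{tk\Qm/2}\ :\ \HH_k\longrightarrow W_t\HH_k .
\]
\end{definition}

\begin{remark}
For imaginary $\tau$, the operators $W_\tau$ form the unitary prequantum flow of $H$, with a rescaled time. By (c), $W_t$ is its analytic continuation on $\HH_k$. Thus $C_t$ is the transform of \cite[\S5.2]{BHKMN} for $h=-H/2$, with the Toeplitz operator as quantum operator.
\end{remark}

\subsection{The pairing between opposite times}
We pair smooth sections at times $t$ and $-t$ by
\[
 (u,v)_t:=\langle W_tu,W_{-t}v\rangle_0 .
\]
On $\HH_k$ this is the Blattner--Kostant--Sternberg pairing between $J_t$ and $J_{-t}$, without half-forms. The next identity is the reason why the backward lifespan matters.

\begin{lemma}\label{lem_shift}
For $s,s'\in\HH_k$ and $|t|\leq T$,
\[
 (s,s')_t=\langle s,s'\rangle_0,\qquad(\dot\phi_ts,s')_t=\langle Hs,s'\rangle_0 .
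\]
\end{lemma}

\begin{proof}
For $j=0,1$ consider $\tau\mapsto\langle H^jW_\tau s,W_{-\bar\tau}s'\rangle_0$. It is continuous on $\Sigma$ and, by Lemma~\ref{lem_W}(c), holomorphic in the interior. On the imaginary axis $-\bar\tau=\tau$, and there $W_\tau$ is unitary for $\langle\,,\rangle_0$ and commutes with $H$. So the function equals $\langle H^js,s'\rangle_0$ on that axis, hence everywhere. Take $\tau=t$ and use Lemma~\ref{lem_W}(a).
\end{proof}

We also need a version of Tuynman's integration by parts \cite{Tu} for two complex structures.

\begin{lemma}\label{lem_parts}
For $s,s'\in\HH_k$, $|t|,|t'|\leq T$ and a smooth complex vector field $Y$,
\[
 |\langle W_t\nabla^t_Ys,W_{t'}s'\rangle_0|\leq C\|Y\|_{C^1}\|s\|_t\|s'\|_{t'} .
\]
\end{lemma}

\begin{proof}
The Hermitian form $-i\omega_0(Z,\overline Z)$ is positive on $T^{1,0}_{J_{t'}}$ and negative on $T^{0,1}_{J_t}$, so these two bundles are complementary. Decompose $f_t^*Y=Y'+Y''$ accordingly. The sections $u=W_ts$ and $u'=W_{t'}s'$ satisfy $\nabla^0_{Y''}u=0$ and $\nabla^0_{\overline{Y'}}u'=0$. Hence
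\[
 \langle\nabla^0_{f_t^*Y}u,u'\rangle_0=\int_XY'\big(u\,\overline{u'}e^{-k\phi_0}\big)\,dV_0=-\langle(\dv Y')u,u'\rangle_0 . \qedhere
\]
\end{proof}

Finally, the pairing is uniformly nondegenerate. This belongs to the calculus of Fourier integral operators between two Kähler quantizations, see \cite{Cha}. We give a direct proof in Appendix~\ref{app}.

\begin{proposition}\label{prop_nondeg}
For $s\in\HH_k$,
\[
 \|s\|_t\leq C\sup\big\{|(s,s')_t|\ \big|\ s'\in\HH_k,\ \|s'\|_{-t}=1\big\} .
\]
\end{proposition}

\subsection{Convergence of the quantum potentials}
The classical Hamiltonian is conserved along the leaves. Its Toeplitz operator turns out to be almost conserved in the norm of time $t$, although this norm may differ from the initial one by factors exponential in $k$.

\begin{proposition}\label{prop_conserved}
For $s\in\HH_k$ we have $\|(\Qm-\Qm_t)s\|_t\leq Ck^{-1}\|s\|_t$.
\end{proposition}

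\begin{proof}
Let $s'\in\HH_k$. By Lemma~\ref{lem_shift},
\[
 (\Qm s,s')_t=\langle\Qm s,s'\rangle_0=\langle Hs,s'\rangle_0=(\dot\phi_ts,s')_t ,
\]
and therefore
\begin{equation}\label{diffQ}
 \big((\Qm-\Qm_t)s,s'\big)_t=\big((1-\Pi_t)(\dot\phi_ts),s'\big)_t .
\end{equation}
Consider the smooth section $u=k\dot\phi_ts+\nabla^t_{V_t}s$. In local coordinates $\nabla^t_js=\partial_js-k(\phi_t)_js$, so that
\[
 \partial_{\bar l}u=k(\dot\phi_t)_{\bar l}\,s+(\partial_{\bar l}V_t^j)\nabla^t_js-kV_t^j(\phi_t)_{j\bar l}\,s=(\partial_{\bar l}V_t^j)\nabla^t_js .
\]
Proposition~\ref{prop_std}(a) and (b) give $\|(1-\Pi_t)u\|_t\leq C\|s\|_t$. Lemma~\ref{lem_parts} with $t'=t$ gives $\|\Pi_t\nabla^t_{V_t}s\|_t\leq C\|s\|_t$. Now
\[
 k(1-\Pi_t)(\dot\phi_ts)=(1-\Pi_t)u+\Pi_t\nabla^t_{V_t}s-\nabla^t_{V_t}s .
\]
Pair each term on the right with $s'$. The first two pairings are at most $C\|s\|_t\|s'\|_{-t}$ by the Cauchy--Schwarz inequality, and so is the third by Lemma~\ref{lem_parts} with $t'=-t$. The claim follows from (\ref{diffQ}) and Proposition~\ref{prop_nondeg}.
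\end{proof}

\begin{theorem}\label{thm_conv}
Let $\phi_t$, $|t|\leq T$, be a smooth geodesic in $\cM$. There is a constant $C$ such that, for $k$ large and $|t|\leq T$:
\begin{itemize}
\item[(a)] $C^{-1}\|s\|_0\leq\|C_ts\|_0\leq C\|s\|_0$ for all $s\in\HH_k$;
\item[(b)] $\big|\psi^k_t-\frac{n\log k}{k}-(\phi_t-\phi_0)\big|\leq C/k$ on $X$.
\end{itemize}
In particular $\psi^\qu_t=\phi_t-\phi_0$ for $|t|\leq T$, and $t_\qu\geq\min\{t_+,t_-\}$ for all smooth initial data.
\end{theorem}

\begin{proof}
Put $s_t=e^{tk\Qm/2}s$, so that $\|C_ts\|_0=\|s_t\|_t$. The logarithmic derivative of $dV_t$ is a bounded function, and $\langle\dot\phi_ts_t,s_t\rangle_t=\langle\Qm_ts_t,s_t\rangle_t$. Hence
\[
 \frac d{dt}\|s_t\|_t^2=k\re\langle(\Qm-\Qm_t)s_t,s_t\rangle_t+O(\|s_t\|_t^2)=O(\|s_t\|^2_t)
\]
by Proposition~\ref{prop_conserved}. Gronwall's lemma gives (a).

By (a), we may replace $\|s\|_0$ by $\|s_t\|_t$ in (\ref{extremal}) at the cost of a bounded factor. The supremum then becomes $e^{k(\phi_t-\phi_0)(x)}|\Pi_t(x,x)|$, and (b) follows from Proposition~\ref{prop_std}(c).

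For the last assertion, note that (\ref{geod}) determines all time derivatives at $t=0$. A forward and a backward smooth solution with the same data therefore join to a smooth geodesic.
\end{proof}

\section{Mabuchi rays generated by a local circle action}\label{sec_rays}

\subsection{The rays}
Fix a chart $z$ centered at a point $o\in X$, a holomorphic frame of $L$ over it, and a ball $D=\{|z|<r\}$ with closure in the chart, such that
\[
 \cM_D:=\{\phi\in\cM\mid\phi=|z|^2\text{ on }D\}
\]
is nonempty. Such a choice always exists. Indeed, any $\phi\in\cM$ equals $|z|^2+O(|z|^3)$ in a suitable chart and frame, and cutting off the remainder on a small ball is a $C^2$-small change. The set $\cM_D$ is open in a closed affine subspace of a Fréchet space, so it is a Baire space in the $C^\infty$ topology.

The circle acts on $D$ by rotations, with moment map $|z|^2$. In general this action does not extend to $X$. Fix a smooth convex function $b$ on $[0,\infty)$ with
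\[
 b>0\ \text{ on }[0,r^2),\qquad b=0\ \text{ on }[r^2,\infty) .
\]
We also write $b$ for the function $b(|z|^2)$, extended by zero to $X$, and we take $H=-b$. As for toric manifolds \cite{Gu} and in \cite[\S2.3]{BHKMN}, the geodesic is found by a Legendre transform. For $t\geq0$ and $z\neq0$ put
\begin{equation}\label{legendre}
 \psi_t(z)=\sup_{\mu\geq0}\big(\mu\log|z|^2-\mu\log\mu+\mu-tb(\mu)\big)-|z|^2 .
\end{equation}
We use the same formula for $t>-t_b$, where $t_b^{-1}:=\max_\mu\mu b''(\mu)$.

\begin{proposition}\label{prop_ray}
The function $\psi_t$ extends smoothly to $z=0$, with $\psi_t(o)=-tb(0)$, and vanishes for $|z|\geq r$. Extend it by zero to $X$. For every $\phi\in\cM_D$, the path $\phi+\psi_t$, $t>-t_b$, is a smooth geodesic with initial data $(\phi,-b)$. Thus $t_+=\infty$ and $t_-\geq t_b$.
\end{proposition}

\begin{proof}
Since $1+t\mu b''>0$, the expression in (\ref{legendre}) is strictly concave in $\mu$. Its maximum is attained where $|z|^2=\mu e^{tb'(\mu)}$. The right-hand side is a diffeomorphism of $[0,\infty)$ which is the identity on $[r^2,\infty)$. So $\mu$ is a smooth function of $(t,|z|^2)$, and so is
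\[
 F:=|z|^2+\psi_t=\mu+t\big(\mu b'(\mu)-b(\mu)\big) .
\]
This proves the first sentence.

With $y=\log|z|^2$ we have $F_y=\mu$ and $\dot F=-b(\mu)$. The eigenvalues of the complex Hessian of $F$ are $\mu/|z|^2=e^{-tb'(\mu)}$ and $\partial\mu/\partial|z|^2$, and both are positive. Moreover $\dot\mu=\dot F_y=-b'\mu_y$, whence $\ddot F=(b')^2\mu_y=\dot F_y^2/F_{yy}$. This is (\ref{geod}) for a radial function. Outside $D$ the path is constant.
\end{proof}

\subsection{Fourier harmonics of coherent states}
Let $B=-\Qm$ be the Toeplitz operator with symbol $b$, so that $0\leq B\leq b(0)$. We compare it with its model on the Fock space of entire functions in $L^2(\CC^n,d\nu)$, where $d\nu$ is $\pi^{-n}e^{-k|z|^2}$ times Lebesgue measure. From now on, $O(\cdot)$ applied to a section refers to its $L^2$ norm.

Fix $p\in D$. After a unitary change of coordinates, $p=(|p|,0,\dots,0)$. The \emph{coherent state} $c_p\in\HH_k$ is defined by $\langle s,c_p\rangle=k^{-n/2}s(p)e^{-k|p|^2/2}$. By (\ref{extremal}),
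\begin{equation}\label{psi_cp}
 e^{k\psi^k_t(p)}=k^n\|e^{-tkB/2}c_p\|^2 .
\end{equation}
The corresponding unit vector of the Fock space decomposes into harmonics of the circle action:
\[
 c^0_p=k^{n/2}e^{k|p|z_1-k|p|^2/2}=\sum_{j\geq0}a_je_j ,
\]
where
\[
 e_j=\Big(\frac{k^{j+n}}{j!}\Big)^{1/2}z_1^j,\qquad a_j=e^{-k|p|^2/2}\Big(\frac{(k|p|^2)^j}{j!}\Big)^{1/2} .
\]
The $e_j$ are orthonormal, and they remain orthogonal for every radial weight. Put
\[
 \beta_j=\int b\,|e_j|^2d\nu,\qquad N_R(f)=\Big(\int_{|z|>R}|f|^2d\nu\Big)^{1/2} .
\]
Under $|e_j|^2d\nu$ the variable $k|z|^2$ has the Gamma distribution with parameter $j+n$. It follows that $\beta_j-b(j/k)\to0$ uniformly in $j$. It also follows that for each $R>r$ there is $c>0$ with
\begin{equation}\label{tail_e}
 N_R(e_j)\leq e^{-ck}\qquad\text{for all }j\leq kr^2 .
\end{equation}
Since $|c^0_p|^2e^{-k|z|^2}=k^ne^{-k|z-p|^2}$, we have for $R>|p|$
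\begin{equation}\label{tail_c}
 \sum_ja_j^2N_R(e_j)^2=N_R(c^0_p)^2\leq k^Ce^{-k(R-|p|)^2} .
\end{equation}

\begin{lemma}\label{lem_model}
Let $|p|<R<R'$, and let $\phi\in\cM_D$ equal $|z|^2$ on $\{|z|<R'\}$. Let $0\leq\theta\leq1$ be a radial cutoff with compact support in this ball and equal to $1$ on $\{|z|\leq R\}$. Let $F$ be a function on $[0,b(0)]$ whose supremum norm and Lipschitz constant are at most $\Lambda$. Then:
\begin{itemize}
\item[(a)] $F(B)\Pi(\theta e_j)=F(\beta_j)\,\theta e_j+O\big(\Lambda N_R(e_j)\big)$, uniformly in $j$;
\item[(b)] $F(B)c_p=\theta\sum_ja_jF(\beta_j)e_j+O\big(\Lambda k^Ce^{-k(R-|p|)^2/2}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Proposition~\ref{prop_std}(a), $\Pi(\theta e_j)=\theta e_j+O(N_R(e_j))$. If $\rho$ is radial and supported in $\{|z|<R'\}$, then $\langle s,\rho e_j\rangle$ equals $\int\rho|e_j|^2d\nu$ times the coefficient of $e_j$ in the Taylor series of $s\in\HH_k$. Taking $\rho=b\theta$ and $\rho=\theta$, we find
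\[
 \Pi(b\theta e_j)=\beta'_j\,\Pi(\theta e_j),\qquad\beta_j'=\frac{\int b\theta|e_j|^2d\nu}{\int\theta|e_j|^2d\nu} .
\]
We have $|\beta'_j-\beta_j|\leq CN_R(e_j)$. This is clear if $N_R(e_j)\leq\frac12$, and otherwise it holds because both numbers lie in $[0,b(0)]$. Thus $(B-\beta_j)\Pi(\theta e_j)=O(N_R(e_j))$. The spectral theorem gives $\|(F(B)-F(\beta_j))v\|\leq\Lambda\|(B-\beta_j)v\|$ for all $v\in\HH_k$, and (a) follows.

(b) Let $\theta_p$ be a cutoff which depends only on $|z-p|$, equals $1$ for $|z-p|\leq R-|p|$, and is supported in $\{|z-p|<R'-|p|\}$. The mean value property of $s(z)e^{-k|p|z_1}$ about $p$ gives
\[
 \Pi(\theta_pc^0_p)=\Big(\int\theta_p|c^0_p|^2d\nu\Big)c_p .
\]
Both $\theta$ and $\theta_p$ equal $1$ for $|z-p|\leq R-|p|$, so
\[
 c_p=\Pi(\theta c^0_p)+O\big(k^Ce^{-k(R-|p|)^2/2}\big) .
\]
It remains to sum (a) with the weights $a_j$. Fix $\kappa\geq R^2$ so large that $a_j\leq e^{-j}$ for $j>\kappa k$. The Cauchy--Schwarz inequality and (\ref{tail_c}) then give
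\[
 \sum_ja_jN_R(e_j)\leq(\kappa k+1)^{1/2}N_R(c^0_p)+Ce^{-\kappa k}\leq k^Ce^{-k(R-|p|)^2/2} . \qedhere
\]
\end{proof}

Define a continuous function $w$ on $X$ by
\[
 w=-(r-|z|)^2\ \text{ on }D,\qquad w=0\ \text{ on }X\setminus D .
\]

\begin{corollary}\label{cor_upper}
For every $\phi\in\cM_D$, $t\geq0$ and $p\in X$,
\[
 \limsup_{k\to\infty}\psi^k_t(p)\leq\max\{\psi_t(p),w(p)\} .
\]
If $\psi_t(p)>w(p)$, or if $p\notin D$, then $\psi^k_t(p)\to\psi_t(p)$.
\end{corollary}

\begin{proof}
Let $p\in D$ and $|p|<R<R'=r$. Lemma~\ref{lem_model}(b) and (\ref{tail_c}) give
\[
 \|e^{-tkB/2}c_p\|=\Big(\sum_ja_j^2e^{-tk\beta_j}\Big)^{1/2}+O\big(k^Ce^{-k(R-|p|)^2/2}\big) .
\]
By Stirling's formula, with $\mu=j/k$, the quantity $\frac1k\log\sum_ja_j^2e^{-tk\beta_j}$ converges to the right-hand side of (\ref{legendre}) at $z=p$. For $p=o$ only $j=0$ contributes, and the limit is $-tb(0)$. Both assertions follow from (\ref{psi_cp}) on letting $R\to r$.

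Let $p\notin D$, and let $v\in\HH_k$ be a unit vector proportional to the Bergman kernel at $p$. Then $e^{k\psi^k_t(p)}=|\Pi(p,p)|\,\langle e^{-tkB}v,v\rangle$. By Jensen's inequality the last factor lies between $e^{-tk\langle Bv,v\rangle}$ and $1$. By Proposition~\ref{prop_std}(c), $\langle Bv,v\rangle\to b(p)=0$. Hence $\psi^k_t(p)\to0$.
\end{proof}

\section{The quantum potential of a generic ray}\label{sec_generic}

In this section we show that the bound of Corollary~\ref{cor_upper} is generically attained, and we deduce that the quantum lifespan is finite.

\subsection{Coupling of harmonics}
A perturbation of the metric just outside $D$ leaves $\psi_t$ unchanged. We choose one which couples two harmonics. The first, of weight $j\approx kr|p|$, is the largest harmonic of $c_p$ on the sphere $|z|=r$. The second has weight $m$ slightly below $kr^2$, so it is hardly damped by $e^{-tkB/2}$.

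\begin{proposition}\label{prop_dense}
For $p\in D$ and an integer $l\geq1$, the set
\[
 \OO_{p,l}=\big\{\phi\in\cM_D\ \big|\ \psi^k_l(p)>w(p)-1/l\text{ for some }k\geq l\big\}
\]
is open and dense in $\cM_D$.
\end{proposition}

\begin{proof}
For fixed $k$, the number $\psi^k_l(p)$ depends continuously on $\phi$, so the set is open.

For $\phi\in\cM_D$, the function $\phi-|z|^2$ vanishes to infinite order on $\overline D$. Cutting it off near $\overline D$, we approximate $\phi$ in $C^\infty$ by metrics equal to $|z|^2$ on a larger ball. It is therefore enough to approximate a metric $\phi$ which equals $|z|^2$ on $\{|z|<R'\}$ for some $R'>r$. Fix $R\in(r,R')$ and $\theta$ as in Lemma~\ref{lem_model}, and put $d=r-|p|$.

\smallskip
\emph{Step 1: the perturbation.} Fix $c>0$ such that (\ref{tail_e}) holds, $c\leq(R-r)^2/2$ and $c\leq1/(4l)$. Then fix $0<\eta<\min\{r,R-r\}$ so small that $\lambda=(r-\eta)^2$ satisfies
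\begin{equation}\label{eta}
 \lambda>r|p|,\qquad4r\eta+\tfrac l2\,b(\lambda)<\tfrac c2 .
\end{equation}
Let $\rho\geq0$ be a nonzero smooth function with support in $(r,r+\eta)$. Put
\[
 \delta=e^{-ck},\qquad m=\lfloor k\lambda\rfloor,\qquad j=\lfloor kr|p|\rfloor ,
\]
and, for $\alpha\in\RR$,
\[
 \chi=2\rho(|z|)\re\Big(e^{i\alpha}\big(z_1/|z|\big)^{m-j}\Big),\qquad\widetilde\phi=\phi+\delta\chi .
\]
All estimates below are uniform in $\alpha$. Since $\|\chi\|_{C^N}\leq C_Nk^N$, we have $\widetilde\phi\in\cM_D$ for large $k$, and $\widetilde\phi\to\phi$ in $C^\infty$. We will show that for every large $k$ there is an $\alpha$ with $\widetilde\phi\in\OO_{p,l}$.

With $\Delta=\sum_q\partial_q\partial_{\bar q}$, we have $e^{-k\widetilde\phi}dV_{\widetilde\phi}=(1+G)e^{-k\phi}dV_\phi$, where
\begin{equation}\label{G}
 |G-\delta g|\leq k^C\delta^2,\qquad g=(\Delta-k)\chi,\qquad|g|\leq k^C .
\end{equation}
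Both $G$ and $g$ are supported in the shell $\{r<|z|<r+\eta\}$. Norms and inner products will refer to $\phi$. The norm defined by $\widetilde\phi$ differs from it by a factor $1+o(1)$.

\smallskip
\emph{Step 2: Duhamel's formula.} Let $\widetilde B$ be the Toeplitz operator with symbol $b$ for $\widetilde\phi$. Since $bG=0$, we have $\langle(1+G)\widetilde Bs,s'\rangle=\langle Bs,s'\rangle$ for $s,s'\in\HH_k$. In other words,
\begin{equation}\label{BB}
 B-\widetilde B=\Pi G\widetilde B .
\end{equation}
Put $S=lk/2$ and $v=\Pi(\theta e_m)$, so that $\|v\|\leq1$. Duhamel's formula and (\ref{BB}) give
\begin{equation}\label{duhamel}
 \langle e^{-S\widetilde B}v,c_p\rangle-\langle e^{-SB}v,c_p\rangle=\int_0^S\big\langle G\,\widetilde Be^{-\sigma\widetilde B}v,\ e^{-(S-\sigma)B}c_p\big\rangle\,d\sigma .
\end{equation}

We estimate the two sections in the integrand. By Lemma~\ref{lem_model}(a) and (\ref{tail_e}), $v=\theta e_m+O(\delta)$ and $(B-\beta_m)v=O(\delta)$. By (\ref{G}) and (\ref{BB}), it follows that $(\widetilde B-\beta_m)v=O(k^C\delta)$. The function $xe^{-\sigma x}$ is $1$-Lipschitz on $[0,\infty)$, so the spectral theorem for $\widetilde B$ gives
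\[
 \widetilde Be^{-\sigma\widetilde B}v=\beta_me^{-\sigma\beta_m}\theta e_m+O(k^C\delta) .
\]
Since $(R-|p|)^2\geq d^2+2c$, Lemma~\ref{lem_model}(b) gives
\[
 e^{-(S-\sigma)B}c_p=\theta\sum_qa_qe^{-(S-\sigma)\beta_q}e_q+O\big(k^C\delta e^{-kd^2/2}\big) .
\]
On the shell $\theta=1$, and there the sum has norm at most $N_r(c^0_p)\leq k^Ce^{-kd^2/2}$. Inserting these expressions and (\ref{G}), we find that (\ref{duhamel}) equals
\[
 \delta\beta_m\sum_qa_qI_q\langle ge_m,e_q\rangle+O\big(k^C\delta^2e^{-kd^2/2}\big),
 \qquad I_q=\int_0^Se^{-\sigma\beta_m-(S-\sigma)\beta_q}d\sigma .
\]
Under rotation of $z_1$, the function $g$ is a sum of two terms, of weights $\pm(m-j)$. Hence only $q=j$ and $q=2m-j$ contribute, and
\begin{equation}\label{trig}
 \langle e^{-S\widetilde B}v,c_p\rangle=A_0+Ae^{-i\alpha}+A'e^{i\alpha}+O\big(k^C\delta^2e^{-kd^2/2}\big) .
\end{equation}
Here $A_0,A,A'$ do not depend on $\alpha$, and $A=\delta\beta_mI_ja_j\gamma$, where $\gamma$ is defined by $\langle ge_m,e_j\rangle=\gamma e^{-i\alpha}$.

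\smallskip
\emph{Step 3: the size of the coupling.} Integration by parts gives
\[
 \gamma=\pi^{-n}\int\rho(|z|)\big(\bar z_1/|z|\big)^{m-j}(\Delta-k)\big(e_m\bar e_je^{-k|z|^2}\big) ,
\]
with respect to Lebesgue measure. The operator $\Delta-k$ multiplies $e_m\bar e_je^{-k|z|^2}$ by
\[
 \frac{mj}{|z_1|^2}-k(m+j)+k^2|z|^2-(n+1)k\ \geq\ \frac{(k|z|^2-m)(k|z|^2-j)}{|z|^2}-(n+1)k .
\]
On the shell this is at least $1$ for large $k$, because $j<m\leq k\lambda$ and $\lambda<r^2$. The remaining factors of the integrand are nonnegative, and the mean of $|z_1/|z||^{2m}$ over a sphere is $\binom{m+n-1}{m}^{-1}\geq k^{-C}$. Therefore
\[
 \gamma\geq k^{-C}\Big(\frac{k^{m+j}}{m!\,j!}\Big)^{1/2}r^{m+j}e^{-k(r+\eta)^2} ,
\]
and so
\[
 a_j\gamma\geq k^{-C}\,\frac{(kr|p|)^j}{j!}\Big(\frac{(kr^2)^m}{m!}\Big)^{1/2}e^{-k|p|^2/2-k(r+\eta)^2} .
\]
As $j\leq kr|p|$ and $m\leq kr^2$, Stirling's formula bounds the two fractions below by $k^{-C}e^j$ and $k^{-C}e^m$. Moreover
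\[
 r|p|+\tfrac12(r-\eta)^2-\tfrac12|p|^2-(r+\eta)^2\geq-\tfrac12d^2-4r\eta .
\]
Thus $a_j\gamma\geq k^{-C}e^{-k(d^2/2+4r\eta)}$. Finally, $\beta_m\to b(\lambda)>0$ and
\[
 I_j\geq e^{-S\beta_m}\int_0^Se^{-\sigma b(0)}d\sigma .
\]
By (\ref{eta}) we conclude that, for large $k$,
\[
 A\geq\delta^{3/2}e^{-kd^2/2} .
\]

\smallskip
\emph{Step 4: conclusion.} The maximum modulus of a trigonometric polynomial is at least the modulus of each coefficient, and the error in (\ref{trig}) is $o(A)$. So there is an $\alpha$ with $|\langle e^{-S\widetilde B}v,c_p\rangle|\geq A/2$. The left-hand side equals $k^{-n/2}|(e^{-S\widetilde B}v)(p)|e^{-k|p|^2/2}$. Using $v$ as a test section in (\ref{extremal}) for the metric $\widetilde\phi$, we see that its potential satisfies
\[
 \psi^k_l(p)\geq-d^2-3c-o(1)>w(p)-1/l . \qedhere
\]
\end{proof}

\begin{theorem}\label{thm_formula}
There is a dense $G_\delta$ subset of $\cM_D$ such that, for $\phi$ in this subset, the quantum potential of the initial data $(\phi,-b)$ is
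\[
 \psi^\qu_t=\max\{\psi_t,w\}\qquad\text{for all }t\geq0 .
\]
\end{theorem}

\begin{proof}
Let $P\subset D$ be countable and dense. By Baire's theorem and Proposition~\ref{prop_dense}, the intersection of the sets $\OO_{p,l}$, for $p\in P$ and $l\geq1$, is a dense $G_\delta$. Let $\phi$ belong to it, and let $p\in P$ and $t\geq0$.

Since $B\geq0$, formula (\ref{psi_cp}) shows that $\psi^k_t(p)$ is nonincreasing in $t$. For each $l\geq t$ there is therefore a $k\geq l$ with $\psi^k_t(p)>w(p)-1/l$. Hence $\limsup_k\psi^k_t(p)\geq w(p)$.

Together with Corollary~\ref{cor_upper}, this shows that $\limsup_k\psi^k_t$ is at most the continuous function $\max\{\psi_t,w\}$ everywhere, and equals it on the dense set $P\cup(X\setminus D)$. Its upper semicontinuous regularization is therefore this function.
\end{proof}

\subsection{The quantum lifespan}
Theorem~\ref{thm_formula} shows that the quantum potential departs from the smooth geodesic. It remains to see that it does not continue as a different weak geodesic.

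\begin{theorem}\label{thm_counter}
The data of Theorem~\ref{thm_formula} satisfy
\[
 t_+=\infty,\qquad t_b\leq t_-\leq t_\qu\leq r^2/b(0) .
\]
Consequently, for every $(X,L)$ and $\varepsilon>0$ there are smooth initial data with $t_+=\infty$, $t_-\geq1$ and $t_\qu\leq1+\varepsilon$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_ray} and Theorem~\ref{thm_conv}, only the last inequality needs proof. Suppose that $\phi+\psi^\qu_t$ is a weak geodesic on $(0,T)$ with $T>r^2/b(0)$. Then $\EE(\psi^\qu_t)-\EE(\psi_t)$ is affine on $(0,T)$. It vanishes for small $t$ by Theorem~\ref{thm_conv}, hence identically.

Now let $r^2/b(0)<t<T$. We have $\psi^\qu_t\geq\psi_t$, and the inequality is strict near $o$, because $\psi_t(o)=-tb(0)<-r^2=w(o)$. By (\ref{energy}),
\[
 \EE(\psi^\qu_t)-\EE(\psi_t)\geq\frac1{n+1}\int_X(\psi^\qu_t-\psi_t)\,\omega_{\phi+\psi_t}^n>0 ,
\]
a contradiction.

For the final assertion, choose a smooth function $0\leq\zeta<1$ on $[0,\infty)$ which vanishes near $0$ and on $[r^2,\infty)$, is positive just to the left of $r^2$, and has integral at least $r^2/(1+\varepsilon)$. Put
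\[
 b(\mu)=\int_\mu^\infty(y-\mu)\,\zeta(y)\,\frac{dy}y .
\]
Then $\mu b''=\zeta$, so $t_b>1$, and $b(0)=\int\zeta\geq r^2/(1+\varepsilon)$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] The bound $t_\qu\geq\min\{t_+,t_-\}$ cannot be replaced by $t_\qu\geq\min\{t_+,(1+\varepsilon)t_-\}$ for any $\varepsilon>0$, on any polarized manifold.
\item[(ii)] Suppose that $X$ is toric, that $z$ is the standard chart at a fixed point, and that $\phi\in\cM_D$ is torus-invariant. Then $\psi^\qu_t=\psi_t$ for all $t\geq0$ by \cite{RZ1}. So an arbitrarily small perturbation of the metric, made where $H$ vanishes identically, changes the quantum lifespan from infinite to at most $r^2/b(0)$.
\end{itemize}
\end{remark}

\section{An outlook on the remaining cases}\label{sec_outlook}

Two restricted forms of the conjecture are not decided by our results.

The first concerns real-analytic data with $t_-<t_+$. Theorem~\ref{thm_conv} applies to them up to time $t_-$. Our counterexamples use a Hamiltonian which is constant on an open set, so they say nothing about later times in the analytic category.

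The second concerns smooth data with $t_-=0<t_+$. Theorem~\ref{thm_conv} gives no information about them, whereas every ray of Section~\ref{sec_rays} has $t_->0$. We do not know whether $t_\qu$ can vanish in this case. The locally regular rays of Ross and Witt Nyström \cite{RWN} are a natural place to look, since they carry a circle action near a submanifold without any symmetry of the metric.

\appendix

\section{Nondegeneracy of the pairing}\label{app}

We prove Proposition~\ref{prop_nondeg}. In the space of $L^2$ sections with the inner product $\langle\,,\rangle_0$, let $P$ and $P'$ be the orthogonal projections onto $W_t\HH_k$ and $W_{-t}\HH_k$. They are the Bergman projections of $(X,\omega_0,J_t)$ and $(X,\omega_0,J_{-t})$. We must show that $\|P'u\|_0\geq c\|u\|_0$ whenever $Pu=u$.

\subsection{The linear model}
For $x\in X$, give the trivial line bundle on $T_xX$ the connection with the constant curvature of $L$ at $x$, in the radial gauge. Let $\Pm_x$ and $\Pm'_x$ be the orthogonal projections of $L^2(T_xX)$ onto the sections which are holomorphic for $J_t(x)$ and $J_{-t}(x)$. Their ranges are Fock spaces, and they contain positive Gaussians $g_x$ and $g'_x$ of norm one.

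Both projections commute with the magnetic translations, which act irreducibly on each range. By Schur's lemma,
\[
 \Pm_x\Pm'_x\Pm_x=a(x)\Pm_x,\qquad a(x)=\|\Pm'_xg_x\|^2\geq\langle g_x,g'_x\rangle^2>0 .
\]
The function $a$ is continuous in $(t,x)$, so it has a positive lower bound.

\subsection{Passage to the manifold}
Use normal coordinates at $x$, and trivialize $L$ by radial parallel transport. The near-diagonal expansion of the Bergman kernel (\cite{DLM}, \cite[\S4.2]{MM}) states in particular that
\[
 k^{-n}P\big(Z/\sqrt k,Z'/\sqrt k\big)\longrightarrow\Pm_x(Z,Z') ,
\]
locally uniformly in $(Z,Z')$ and uniformly in $(t,x)$. The same holds for $P'$. One chart serves for both projections. Indeed, the two normal charts differ by $O(|Z|^2)$ and the two frames of $L^k$ by a phase $O(k|Z|^3)$, and these discrepancies disappear after rescaling.

Let $K(x,y)$ be the kernel of $PP'P-aP$, where $a$ acts by multiplication. By Proposition~\ref{prop_std}(c),
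\[
 |K(x,y)|\leq Ck^ne^{-c\sqrt k\,d(x,y)} .
\]
The bounds of that proposition also justify dominated convergence in the rescaled composition. Hence $k^{-n}K(0,Z/\sqrt k)$ converges to the kernel of $\Pm_x\Pm'_x\Pm_x-a(x)\Pm_x=0$, locally uniformly in $Z$ and uniformly in $(t,x)$. It follows that
\[
 \sup_x\int_X|K(x,y)|\,dV_0(y)\longrightarrow0,\qquad\sup_y\int_X|K(x,y)|\,dV_0(x)\leq C .
\]
By Schur's test, $\|PP'P-aP\|\to0$ uniformly in $t$. For $u=Pu$ we obtain
\[
 \|P'u\|_0^2=\langle PP'Pu,u\rangle_0\geq\big(\min a-o(1)\big)\|u\|_0^2 ,
\]
which proves the proposition. \qed

\end{document}
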